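\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,a4wide}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\KK}{\mathscr{K}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\ess}{\operatorname{spec}_{\mathrm{ess}}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Example}[Lemma]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Instability of embedded spectrum]{Instability of embedded spectrum
without assumptions on the geometry at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every complete Riemannian manifold, embedded spectrum of the
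Laplace-Beltrami operator is destroyed by typical perturbations of the metric in
an arbitrarily small open set. For almost every perturbation, the spectrum is
purely absolutely continuous on the essential support of the absolutely
continuous spectrum, and the singular spectrum is simple. For a Baire generic
perturbation, every positive eigenvalue is simple and isolated. This extends
theorems of Uhlenbeck and Colin de Verdi\`ere to manifolds with arbitrary ends.
The first result relies on a Hilbert-Schmidt estimate for the gradient of the heat
semigroup, from which we derive a spectral averaging theorem that needs no
monotonicity. As a consequence of the second, generic complete noncompact
manifolds of positive curvature have no square integrable eigenfunctions.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a complete Riemannian manifold and let $H_g\geq0$ be the
self-adjoint realization of $-\Delta_g$ in $L^2(M,g)$. The spectral theorem splits
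$H_g$ into three parts,
$$
H_g=H_g^{\mathrm{ac}}\oplus H_g^{\mathrm{sc}}\oplus H_g^{\mathrm{pp}} .
$$
The absolutely continuous part is robust. G\"uneysu and Thalmaier \cite{GT},
building on \cite{HPW}, have shown that up to unitary equivalence it survives
every quasi-isometric change of the metric which is integrable against a weight
made of local Ricci and heat kernel bounds. The singular part
$H_g^{\mathrm{sc}}\oplus H_g^{\mathrm{pp}}$ is expected to behave in the opposite
way wherever it overlaps with other spectrum. Embedded eigenvalues do occur, for
instance as cusp forms on arithmetic quotients, but they should disappear under a
typical change of the metric.

On a closed manifold the only possible overlap is a multiple eigenvalue, and
Uhlenbeck \cite{Uh} proved that generic metrics have none. The basic noncompact
result is due to Colin de Verdi\`ere \cite{CdV}:\smallskip

\emph{After a generic compactly supported conformal change of the metric, a
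hyperbolic surface of finite area with cusps has no eigenvalue in
$(1/4,\infty)$.}\smallskip

Related theorems were obtained by Phillips and Sarnak \cite{PS} and by Hillairet
and Judge \cite{HJ} in constant curvature, and by Agmon, Herbst and Skibsted
\cite{AHS} for $N$-body operators. All these works use a precise description of
the operator at infinity, which supplies a meromorphic continuation, a separation
of variables or a Mourre estimate. A second group of results needs no such
description, but concerns perturbations of rank one. Here Gordon \cite{Go} and del
Rio, Makarov and Simon \cite{DMS} proved generic absence of embedded eigenvalues.
Jak\v{s}i\'c and Last \cite{JL1,JL2}, using spectral averaging as in \cite{SW},
proved that for Anderson type operators the absolutely continuous spectrum is
almost surely pure and the singular spectrum is almost surely simple. For the
difficulties that appear in higher rank, see \cite{NNS}.

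A change of metric has infinite rank, affects the principal symbol, and has no
sign (cf.\ Example \ref{nosign}). To our knowledge, it has remained open whether
any of these conclusions holds on a general complete manifold. We show that all
of them do. Fix a nonempty relatively compact open set $U\subset M$. Theorem
\ref{main} states:\smallskip

\emph{For almost every perturbation of $g$ in $U$, the spectrum is purely
absolutely continuous on the essential support of the absolutely continuous
spectrum, and the singular part has multiplicity one.}\smallskip

Its topological counterpart, Theorem \ref{baire}, applies to the whole essential
spectrum, whatever its type:\smallskip

\emph{For a residual set of perturbations of $g$ in $U$, every positive eigenvalue
is simple and isolated in the spectrum.}\smallskip

Nothing is assumed about curvature, injectivity radius, volume or topology. Our
perturbations range over general symmetric tensors. We make no claim within a
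conformal class or among metrics of constant curvature, so the Phillips-Sarnak
conjecture is not affected.

The starting point is the mechanism of \cite{GT}. The difference of two
Laplacians is a form in $(u,du)$ which involves only the zeroth order deviation of
the metrics, and the heat semigroup turns $u\mapsto(u,du)$ locally into a
Hilbert-Schmidt operator. The Bismut type estimate of \cite{GT} bounds its norm
without reference to the rest of the manifold. There, this serves to verify a
trace class condition. Here it has two other uses. It replaces the limiting
absorption principle, and it bounds the total local weight of the eigenfunctions
of all closed manifolds that contain a given piece of $M$.

The second use leads to an averaging theorem (Theorem \ref{aver}). As in Wegner's
argument \cite{We}, we change variables from a parameter to an eigenvalue, and as
in the work of Erd\H{o}s and Hasler \cite{EH} on magnetic fields, a nonvanishing
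gradient takes the place of a sign. The new ingredient is a bound on the number
of transversal crossings of a given energy which does not depend on the ambient
manifold. It is combined with a form of the Fermi golden rule, the idea behind
\cite{CdV,PS,AHS}, that holds at almost every energy.

\section{Main results}

Let $M$ be a smooth connected manifold without boundary, of dimension $m\geq2$.
We fix a complete metric $g$ and a nonempty relatively compact open set
$U\subset M$, and put
$$
\MM_U:=\{h:\ h\text{ is a smooth Riemannian metric and }h=g\text{ on }M\setminus U\}.
$$
With the $C^\infty$-topology this is a Baire space, and its elements are complete.
We write $\mu_h$ for the volume measure, $E_h$ for the spectral resolution of
$H_h$, and $\sigma_{h,f}:=\|E_h(\cdot)f\|^2_{L^2(M,h)}$.

An \emph{essential support} of $H_g^{\mathrm{ac}}$ is a Borel set
$\Sigma\subset(0,\infty)$ which, up to a Lebesgue null set, is the union of the
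sets $\{d\sigma_{g,f}/d\lambda>0\}$ as $f$ runs through a countable total subset
of $L^2(M,g)$. For $h\in\MM_U$, the operators $H_h^{\mathrm{ac}}$ and
$H_g^{\mathrm{ac}}$ are unitarily equivalent by \cite[Theorem 1]{GT}, and
$\ess(H_h)=\ess(H_g)$ by \cite{DL}. Thus neither $\Sigma$ nor the essential
spectrum depends on $h$.

To give a meaning to ``almost every'', fix smooth real symmetric $2$-tensors
$k_1,k_2,\dots$ with compact supports in $U$ such that
\begin{itemize}
\item $\sum_j\sup|k_j|_g\leq1/2$, and $\sum_j\|k_j\|_{C^l}<\infty$ for every $l$,
\item a continuous symmetric $2$-tensor $T$ on $U$ vanishes if
$\int\langle T,k_j\rangle_g\,d\mu_g=0$ for all $j$.
\end{itemize}
Any dense sequence of test tensors has these properties after rescaling. Let $\PP$
be the product of the uniform distributions on $\Omega:=[-1,1]^{\mathbb N}$, and set
$$
g_\omega:=g+\sum_j\omega_jk_j\in\MM_U,\qquad\omega\in\Omega .
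$$
The map $\omega\mapsto g_\omega$ is continuous on the compact space $\Omega$. In
subscripts we abbreviate $g_\omega$ to $\omega$.

\begin{Theorem}\label{main}
Let $\Sigma$ be an essential support of $H_g^{\mathrm{ac}}$ and let
$N\subset(0,\infty)$ be a Borel set of Lebesgue measure zero. Then for
$\PP$-almost every $\omega$:
\begin{enumerate}
\item[(a)] $E_\omega(N)=0$;
\item[(b)] $\Ran E_\omega(\Sigma)$ is contained in the absolutely continuous
subspace of $H_\omega$;
\item[(c)] $H_\omega^{\mathrm{sc}}\oplus H_\omega^{\mathrm{pp}}$ has spectral
multiplicity at most one.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{baire}
For all $h$ in a residual subset of $\MM_U$, every positive eigenvalue of $H_h$ is
simple and is an isolated point of $\spec(H_h)$. In particular, $H_h$ has no
eigenvalue in $\ess(H_h)\setminus\{0\}$.
\end{Theorem}

The energy $0$ has to be excluded, since the constants are eigenfunctions whenever
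the volume is finite.

\begin{Corollary}\label{full}
Assume that $\ess(H_g)\setminus\Sigma$ has Lebesgue measure zero. Then for almost
every $\omega$ the operator $H_\omega$ has no singular continuous spectrum and no
positive eigenvalue in its essential spectrum. Metrics with these properties are
dense in $\MM_U$.
\end{Corollary}

\begin{proof}
Apply Theorem \ref{main} with $N=\ess(H_g)\setminus(\Sigma\cup\{0\})$. Since $\PP$
has full support, $g$ is a limit of such metrics. Any element of $\MM_U$ can play
the role of $g$.
\end{proof}

By the spectral decomposition of \cite{La,Mu}, the assumption holds on arithmetic
locally symmetric manifolds of finite volume, of any dimension and rank. Thus a
typical perturbation in one small ball removes all their embedded eigenvalues at
once.

Absence of eigenvalues under nonnegative curvature has been proved under various
additional conditions at infinity \cite{EF,Do}. Generically, no such condition is
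needed:

\begin{Corollary}\label{pos}
Assume that $M$ is noncompact and $\mathrm{Ric}_g\geq0$. Then $H_h$ has no
eigenvalue for all $h$ in a residual subset of $\MM_U$. If $g$ has positive Ricci
or positive sectional curvature, then it is a $C^\infty$-limit of metrics in
$\MM_U$ which satisfy the same curvature condition and have no square integrable
eigenfunction.
\end{Corollary}

\begin{proof}
One has $\ess(H_g)=[0,\infty)$ by \cite{Wa}, so Theorem \ref{baire} excludes
positive eigenvalues. The volume is infinite by the Calabi-Yau theorem, which
excludes the eigenvalue $0$. Both strict curvature conditions are open in $\MM_U$.
\end{proof}

The space $V:=W^{1,2}(M,h)$ does not depend on $h\in\MM_U$. All forms and dual
pairings below are complex \emph{bilinear}. We put
$$
b_h(u,v):=\int uv\,d\mu_h,\qquad
A_h(z)(u,v):=\int h^*(du,dv)\,d\mu_h-z\,b_h(u,v),
$$
and also regard $A_h(z)$ as an operator from $V$ to its dual $V'$. It is invertible
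for $z\notin[0,\infty)$ and norm continuous under uniform convergence of $h$. In
particular, $\sigma_{h,f}$ is weakly continuous in $h$. The derivative of
$A_h(\lambda)$ in the direction of a tensor $k$ is
\begin{equation}\label{stress}
\begin{split}
Q^k_{h,\lambda}(u,v)&=-\int\langle k,T_{h,\lambda}(u,v)\rangle_h\,d\mu_h,\\
T_{h,\lambda}(u,v)&:=\tfrac12(du\otimes dv+dv\otimes du)
-\tfrac12\big(h^*(du,dv)-\lambda uv\big)h .
\end{split}
\end{equation}
We write $Q^j$ for $Q^{k_j}$. The usual spectral averaging requires a direction
$k$ in which this form has a sign. Such a direction need not exist:

\begin{Example}\label{nosign}
On $\R^m$ with $m\geq3$, let $\lambda>0$, $a^2=\lambda/(m-2)$ and
$\beta^2=(m-1)a^2$. The functions $e^{ax_1}\cos(\beta x_i)$ and
$e^{ax_1}\sin(\beta x_i)$, $2\leq i\leq m$, solve $\Delta u+\lambda u=0$, and
their tensors $T(u,u)$ add up to zero. Hence no $Q^k$ is definite on the solutions
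of this equation.
\end{Example}

The following substitute is the main tool for Theorem \ref{main}. Let
$(\Omega_j,\PP_j)$ be the product space with the $j$-th factor omitted, and let
$$
\pi_j:\Omega\times(0,\infty)\longrightarrow\Omega_j\times(0,\infty)
$$
be the map that forgets $\omega_j$. We call a Borel set
$Z\subset\Omega\times(0,\infty)$ \emph{thin} if $\pi_j(Z)$ is a
$\PP_j\otimes d\lambda$-null set for every $j$. Countable unions of thin sets are
thin.

\begin{Theorem}\label{aver}
If $Z$ is thin and $Z_\omega:=\{\lambda:(\omega,\lambda)\in Z\}$, then
$E_\omega(Z_\omega)=0$ for almost every $\omega$.
\end{Theorem}

\section{Proof of Theorem \ref{aver}}

By a \emph{domain} we mean a connected, relatively compact open set
$D\supset\overline U$ with smooth (possibly empty) boundary. We write
$\HH:=W^{1,2}(D,g)$, and $\gamma$ for the restriction to $D$. Unique continuation
always refers to Aronszajn's theorem (cf.\ Appendix \ref{app}).

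\begin{Lemma}\label{HS}
Let $(M',h)$ be either $(M,g_\omega)$, or a closed connected manifold that contains
an isometric copy of the $1$-neighbourhood of $D$ in $(M,g_\omega)$. Then for every
$\Lambda>0$ the operator $\gamma E_h([0,\Lambda]):L^2(M',h)\to\HH$ is
Hilbert-Schmidt, with a bound on its norm that is independent of $\omega$ and $M'$.
\end{Lemma}

\begin{proof}
Let $p_t$ be the heat kernel of $(M',h)$. By \cite[Theorem 2]{GT} and
$\int p_1(x,y)\,d\mu_h(y)\leq1$,
$$
\int\big(p_1(x,y)^2+|d_xp_1(x,y)|^2\big)\,d\mu_h(y)\leq
(1+\Psi(x))\sup_yp_1(x,y),
$$
where $\Psi(x)$ depends only on $m$ and on a lower Ricci bound on $B_h(x,1/2)$.
The supremum is bounded in terms of the metric near $x$, by the parabolic $L^1$
mean value inequality (cf.\ \cite{Gu}). Both bounds are uniform in $x\in D$ and
$\omega\in\Omega$. Integration over $D$ bounds the Hilbert-Schmidt norm of
$\gamma e^{-H_h}$, and $e^{H_h}E_h([0,\Lambda])$ has norm at most $e^\Lambda$.
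\end{proof}

\begin{Lemma}\label{nondeg}
Let $h\in\MM_U$, $\lambda>0$, and let $u\neq0$ be a real solution of
$(\Delta_h+\lambda)u=0$ on $D$.
\begin{enumerate}
\item[(i)] The open set $\{u\neq0,\ du\neq0\}$ is dense in $D$. At each of its
points $x$, the linear map $(dv(x),v(x))\mapsto T_{h,\lambda}(u,v)(x)$ is
injective.
\item[(ii)] If $(\Delta_h+\lambda)v=0$ on $D$ and $Q^j_{h,\lambda}(u,v)=0$ for all
$j$, then $v=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $u$ or $du$ vanished on an open set, then $u$ would vanish there by the
equation, and hence on $D$ by unique continuation. Now assume
$T_{h,\lambda}(u,v)(x)=0$. Evaluation on a nonzero vector orthogonal to
$\nabla u(x)$ gives $h^*(du,dv)=\lambda uv$ at $x$. So the symmetric product of
$du$ and $dv$ vanishes, whence $dv(x)=0$ and then $v(x)=0$. This proves (i).

In (ii), the choice of the $k_j$ gives $T_{h,\lambda}(u,v)=0$ on $U$, because the
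pairings defined by $g$ and $h$ differ by a bundle automorphism. Thus $v=0$ on $U$
by (i), and on $D$ by unique continuation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{aver}]
Fix a real $f\in C_c^\infty(M)$, a domain $D\supset\supp f$ and a compact interval
$I\subset(0,\infty)$. Let $\mathfrak m$ be the finite Borel measure
$\sigma_{\omega,f}(d\lambda)\PP(d\omega)$. We will find $C_0$ and, for each
$\delta>0$, numbers $J$ and $C_\delta$ such that
\begin{equation}\label{weg}
\int\prod_{j\leq J}\eta_j\circ\pi_j\;d\mathfrak m\leq
C_0\delta+C_\delta\sum_{j\leq J}\int\eta_j\,d\PP_j\,d\lambda
\end{equation}
for all continuous $\eta_j:\Omega_j\times(0,\infty)\to[0,1]$ supported in
$\Omega_j\times I$.

This implies the theorem. Indeed, let $Z'$ be a compact subset of $Z$ in the
interior of $\Omega\times I$. The sets $\pi_j(Z')$ are compact and null, so we can
take $\eta_j=1$ on $\pi_j(Z')$ with arbitrarily small integral. Hence
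$\mathfrak m(Z')\leq C_0\delta$ for every $\delta$, and $\mathfrak m(Z)=0$ by inner
regularity. It remains to let $f$ run through a countable total set.\smallskip

\emph{Step 1: reduction to closed manifolds.} By doubling large domains, we find
closed connected manifolds $M_n$ which contain isometric copies of an exhaustion
of $(M,g)$. For large $n$, the metrics $g_\omega$ and the function $f$ can be
transplanted to $M_n$. By finite propagation speed \cite{CGT}, for each $s$ the
number $b_\omega(f,\cos(s\sqrt{H_\omega})f)$ is the same on $M_n$ as on $M$ once
$n$ is large. By L\'evy's continuity theorem, the spectral measures of $f$ on $M_n$
converge weakly to $\sigma_{\omega,f}$. By dominated convergence it suffices to
prove \eqref{weg} on $M_n$, with constants independent of $n$.\smallskip

\emph{Step 2: a direction of motion.} Let $\mathscr S$ be the set of triples
$(\omega,\lambda,v)$, where $\lambda\in I$ and $v$ is a real solution of
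$(\Delta_\omega+\lambda)v=0$ on $D$ with $\|v\|_\HH=1$. By interior elliptic
estimates, every sequence in $\mathscr S$ has a subsequence along which $\omega$
and $\lambda$ converge and $v$ converges in $C^\infty_{\mathrm{loc}}(D)$. We claim
that there are $J$ and $c>0$, depending on $\delta$, such that on $\mathscr S$
\begin{equation}\label{dir}
b_\omega(f,v)^2\geq\delta\quad\Longrightarrow\quad
\max_{j\leq J}|Q^j_{\omega,\lambda}(v,v)|\geq c .
\end{equation}
Otherwise a limit would be a solution $v$ with $b_\omega(f,v)\neq0$ and
$Q^j_{\omega,\lambda}(v,v)=0$ for all $j$, contradicting Lemma
\ref{nondeg}.\smallskip

\emph{Step 3: counting crossings.} For $j\leq J$, let
$\mathscr T_j\subset\Omega\times I$ be the closed set of those $(\omega,\lambda)$
for which $(M_n,g_\omega)$ has a real eigenfunction $v$ with eigenvalue $\lambda$,
$\|v\|_\HH=1$ and $|Q^j_{\omega,\lambda}(v,v)|\geq c$. We claim that each fibre of
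$\pi_j$ contains at most $n_0$ points of $\mathscr T_j$, where $n_0$ depends neither
on the fibre nor on $n$.

Take two distinct points $(\omega,\lambda)$ and $(\omega',\lambda)$ of
$\mathscr T_j$ in one fibre, with eigenfunctions $v,v'$. Both
$A_\omega(\lambda)(v,v')$ and $A_{\omega'}(\lambda)(v,v')$ vanish. Their difference
is an integral over $U$, and Taylor's formula gives
$|Q^j_{\omega,\lambda}(v,v')|\leq C|\omega_j-\omega_j'|$. Therefore
$$
c\leq|Q^j_{\omega,\lambda}(v,v)|\leq
C|\omega_j-\omega'_j|+C\|v-v'\|_{W^{1,2}(U)} .
$$
The pairs $(\omega_j,v|_U)$ coming from $\mathscr S$ form a precompact subset of
$[-1,1]\times W^{1,2}(U)$, which does not depend on $n$. Its $c/C$-separated
subsets have bounded cardinality. This proves the claim.\smallskip

\emph{Step 4: change of variables.} Let
$\lambda_0(\omega)\leq\lambda_1(\omega)\leq\cdots$ be the eigenvalues of
$(M_n,g_\omega)$. They are Lipschitz in each $\omega_j$ by the min-max principle.
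Along a coordinate line, the eigenvalues and eigenfunctions can be arranged in real
analytic branches \cite[Chapter VII]{Ka}, and two eigenvalue branches either
coincide or meet finitely often. So for almost every $\omega$,
\begin{equation}\label{FH}
\partial_{\omega_j}\lambda_p(\omega)=Q^j_{\omega,\lambda_p(\omega)}(u,u)
\end{equation}
holds for all $j,p$ and for \emph{every} real $L^2$-normalized eigenfunction $u$ of
$\lambda_p(\omega)$.

For each atom $\lambda\in I$ of $\sigma_{\omega,f}$, let $u_\lambda$ be the
normalized projection of $f$ onto the eigenspace. The mass of the atom is
$b_\omega(f,u_\lambda)^2$. By Lemma \ref{HS},
$\sum_\lambda\|u_\lambda\|_\HH^2\leq C_0$, with $C_0$ independent of
$\delta,\omega,n$. Thus the atoms with
$b_\omega(f,u_\lambda)^2<\delta\|u_\lambda\|^2_\HH$ have total mass at most
$C_0\delta$. For every other atom, \eqref{dir} gives some $j\leq J$ with
$(\omega,\lambda)\in\mathscr T_j$ and
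$$
b_\omega(f,u_\lambda)^2\leq C\|u_\lambda\|_\HH^2\leq
(C/c)\,|Q^j_{\omega,\lambda}(u_\lambda,u_\lambda)| .
$$
By \eqref{FH}, the left hand side of \eqref{weg} is therefore at most
$$
C_0\delta+\frac Cc\sum_{j\leq J}\sum_{p\geq1}\int
1_{\{\lambda_{p-1}(\omega)<\lambda_p(\omega)\}}\,
\big(1_{\mathscr T_j}\cdot\eta_j\circ\pi_j\big)(\omega,\lambda_p(\omega))\,
|\partial_{\omega_j}\lambda_p(\omega)|\,d\PP(\omega).
$$
Apply the area formula to $\omega_j\mapsto\lambda_p(\omega)$ and sum over $p$. Each
point of $\mathscr T_j$ is counted once, so by Step 3 the sum over $p$ is at most
$n_0\int\eta_j\,d\PP_j\,d\lambda$. This is \eqref{weg}.
\end{proof}

\section{Proof of Theorem \ref{main}}

Fix a domain $D$, and let $\gamma^t:\HH'\to V'$ be the transpose of
$\gamma:V\to\HH$. The form $W_\omega(z):=A_\omega(z)-A_g(z)$ is an integral over
$U$, so it defines a symmetric operator $\HH\to\HH'$. For $z\notin[0,\infty)$ put
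$$
\Gamma_\omega(z):=\gamma A_\omega(z)^{-1}\gamma^t,\qquad
\Gamma(z):=\gamma A_g(z)^{-1}\gamma^t,\qquad
L_\omega(z):=1+\Gamma(z)W_\omega(z).
$$
By the resolvent identity, $L_\omega(z)$ has the inverse
$1-\Gamma_\omega(z)W_\omega(z)$, and
\begin{equation}\label{res}
L_\omega(z)\Gamma_\omega(z)=\Gamma(z).
\end{equation}

\begin{Lemma}\label{bv}
There is a Borel set $\mathscr R\subset(0,\infty)$ of full measure such that for
$\lambda\in\mathscr R$ the limit
$\Gamma(\lambda):=\lim_{\epsilon\downarrow0}\Gamma(\lambda+i\epsilon)$ exists in
operator norm. For such $\lambda$ and all $\omega$, the operator
$L_\omega(\lambda):=1+\Gamma(\lambda)W_\omega(\lambda)$ is Fredholm of index zero
on $\HH$.
\end{Lemma}

\begin{proof}
Let $G:=\gamma E_g([0,\Lambda])$. Then $\Gamma(z)-G(H_g-z)^{-1}G^t$ extends
analytically to $|z|<\Lambda$. Since $G$ is Hilbert-Schmidt by Lemma \ref{HS}, the
Birman-\`Entina theorem (cf.\ Appendix \ref{app}) gives the limit for almost every
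$\lambda<\Lambda$, and $\Lambda$ is arbitrary.

The operator $\gamma(H_g-z)^{-1}:L^2(M,g)\to\HH$ is the norm limit of
$G(H_g-z)^{-1}$ as $\Lambda\to\infty$, so it is compact. Hence
$\Gamma(z)-\Gamma(-1)$ is compact. So is $W_\omega(z)-W_\omega(-1)$, by Rellich's
theorem. Thus $L_\omega(\lambda)$ is a compact perturbation of the invertible
operator $L_\omega(-1)$.
\end{proof}

Fix $\lambda\in\mathscr R$ and omit it from the notation. The operator $\Gamma$ is
symmetric for the bilinear pairing. Write $\Gamma=X+iY$, where $X$ and $Y$ commute
with complex conjugation. By the spectral theorem,
$\langle\bar\varphi,Y\varphi\rangle\geq0$ for $\varphi\in\HH'$. We set
$$
\KK_\omega:=\ker L_\omega,\qquad
\widehat\KK_\omega:=\{\psi\in\HH:L_\omega\psi\in\Ran Y\}\supset\KK_\omega .
$$

\begin{Lemma}\label{green}
\begin{enumerate}
\item[(i)] Every $\psi\in\widehat\KK_\omega$ solves $(\Delta_\omega+\lambda)\psi=0$
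on $D$, and $\KK_\omega$ is invariant under conjugation.
\item[(ii)] If $Y\neq0$, then $\widehat\KK_\omega\neq\KK_\omega$.
\item[(iii)] For $u'\in\KK_{\omega'}$ and $\psi\in\widehat\KK_\omega$ one has
$(W_{\omega'}-W_\omega)(u',\psi)=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $\chi\in C_c^\infty(D)$ one has
$A_g(\lambda)(\Gamma\varphi,\chi)=\langle\varphi,\chi\rangle$. The same is true for
$X-iY$, so $A_g(\lambda)(Y\varphi,\chi)=0$. Applying $A_g(\lambda)(\cdot,\chi)$ to
$\psi+\Gamma W_\omega\psi\in\Ran Y$ gives $A_\omega(\lambda)(\psi,\chi)=0$.

If $u\in\KK_\omega$ and $\varphi=W_\omega u$, then
$\langle\bar\varphi,\Gamma\varphi\rangle=-W_\omega(\bar u,u)$ is real. Hence
$\langle\bar\varphi,Y\varphi\rangle=0$, and by positivity
\begin{equation}\label{norad}
YW_\omega u=0\qquad\text{for all }u\in\KK_\omega .
\end{equation}
Thus $u=-XW_\omega u$ and $YW_\omega\bar u=0$, so that $\bar u\in\KK_\omega$. This
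proves (i).

The transpose $1+W_\omega\Gamma$ of $L_\omega$ has the kernel $W_\omega\KK_\omega$,
which annihilates $\Ran Y$ by \eqref{norad}. The Fredholm alternative gives
$\Ran Y\subset\Ran L_\omega$, and (ii) follows.

Finally, inserting $u'=-\Gamma W_{\omega'}u'$ into $W_\omega(u',\psi)$ yields
$$
(W_{\omega'}-W_\omega)(u',\psi)
=\langle W_{\omega'}u',\psi+\Gamma W_\omega\psi\rangle ,
$$
which vanishes by \eqref{norad} for $\omega'$.
\end{proof}

Restoring $\lambda$, we define the exceptional set
$$
Z^D:=\big\{(\omega,\lambda)\in\Omega\times\mathscr R:\
\dim\KK_{\omega,\lambda}\geq2,\ \text{ or }\
\KK_{\omega,\lambda}\neq0\text{ and }Y(\lambda)\neq0\big\}.
$$
It is a Borel set. Indeed, $L_\omega(\lambda)$ is a pointwise limit of norm
continuous functions of $(\omega,\lambda)$, and the dimension of the kernel is upper
semicontinuous on Fredholm operators. The next result says that the sections of
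$Z^D$ have codimension two.

\begin{Lemma}\label{thin}
The set $Z^D$ is thin.
\end{Lemma}

\begin{proof}
Fix $j$. Continuous images of Borel subsets of Polish spaces are universally
measurable. By Fubini's theorem, it therefore suffices to fix
$\lambda\in\mathscr R$ and to show that the closed set
$Z^\lambda:=\{\omega:(\omega,\lambda)\in Z^D\}$ has a null projection to $\Omega_j$.
By Lemma \ref{green}(i), $Z^\lambda$ is the image under $(\omega,u)\mapsto\omega$ of
$$
\mathscr P:=\{(\omega,u):\omega\in Z^\lambda,\ u\in\KK_\omega\text{ real},\
\|u\|_\HH=1\}.
$$
This set is compact, since $L_\omega$ is a continuous family of Fredholm operators.

Let $(\omega,u)\in\mathscr P$. By the definition of $Z^D$ and Lemma
\ref{green}(ii), there is $\psi\in\widehat\KK_\omega\setminus\C u$. By Lemma
\ref{nondeg}(ii), the sequences $(Q^i(u,u))_i$ and $(Q^i(u,\psi))_i$ are linearly
independent. Choose indices $i_1,i_2$ for which their $2\times2$ minor is nonzero.
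Then choose a set $F$ of three indices containing $i_1,i_2,j$, and let $l$ be the
element of $F\setminus\{i_1,i_2\}$.

If $(\omega',u')\in\mathscr P$ tends to $(\omega,u)$ with $\omega'-\omega\in\R^F$,
then Lemma \ref{green}(iii) gives
$$
\sum_{i\in F}(\omega_i'-\omega_i)\,Q^i(u,v)=o(|\omega'-\omega|)
\qquad\text{for }v=u\text{ and }v=\psi .
$$
We solve these two equations for the increments with indices $i_1,i_2$. It follows
that for some $n\in\mathbb N$, all $(\omega',u')\in\mathscr P$ with
$\omega'-\omega\in\R^F$ satisfy
\begin{equation}\label{cone}
|\omega'-\omega|+\|u'-u\|_\HH<1/n\quad\Longrightarrow\quad
|\omega'-\omega|\leq n|\omega_l'-\omega_l| .
\end{equation}

Let $\mathscr P(F,l,n)$ be the set of $(\omega,u)\in\mathscr P$ with this property.
These countably many sets cover $\mathscr P$. They are Borel, because their
complements in $\mathscr P$ are projections of $\sigma$-compact sets. Now fix the
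coordinates outside $F$, and cut the corresponding slice of $\mathscr P(F,l,n)$
into countably many pieces of diameter less than $1/n$. By \eqref{cone}, the points
$\omega$ of each piece lie on a Lipschitz curve in $\R^F\cong\R^3$. After
forgetting $\omega_j$, they form a null set in $\R^2$. Another application of
Fubini's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(D_n)$ be an increasing exhaustion of $M$ by domains, with corresponding
objects $\mathscr R_n$ and $Y_n$. Let $\mathscr D$ be a countable set of real
functions in $C_c^\infty(M)$ which is total in $L^2$. If $\supp f\subset D_n$, then
by Fatou's theorem the value of the form $Y_n(\lambda)$ on the functional
$b_g(f,\cdot)$ is $\pi\,d\sigma_{g,f}/d\lambda$ for almost every $\lambda$. So we
can enlarge $N$ to a Borel null set such that every
$\lambda\in(0,\infty)\setminus N$ lies in all $\mathscr R_n$, and every
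$\lambda\in\Sigma\setminus N$ satisfies $Y_n(\lambda)\neq0$ for all large $n$.

By Lemma \ref{thin}, the set $Z:=(\Omega\times N)\cup\bigcup_nZ^{D_n}$ is thin. By
Theorem \ref{aver}, $E_\omega(Z_\omega)=0$ for almost every $\omega$. We fix such an
$\omega$, and (a) follows.

Let $f\in\mathscr D$ and $\lambda\in\Sigma\setminus Z_\omega$. Take $D=D_n$ so large
that $\supp f\subset D$ and $Y_n(\lambda)\neq0$. Then $\KK_{\omega,\lambda}=0$, so
$L_\omega(\lambda)$ is invertible. By \eqref{res},
$\Gamma_\omega(\lambda+i\epsilon)$ stays bounded as $\epsilon\downarrow0$, and hence
so does the Borel transform of $\sigma_{\omega,f}$. By de la Vall\'ee Poussin's
theorem, the singular part of $\sigma_{\omega,f}$ does not charge
$\Sigma\setminus Z_\omega$. This proves (b).

For (c), let $f_1,f_2\in\mathscr D$ be supported in $D=D_n$. Consider the
$2\times2$ matrix
$$
R(z):=\big(b_\omega(f_i,(H_\omega-z)^{-1}f_k)\big)_{i,k}.
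$$
If $\lambda>0$ is not in $Z_\omega$, then $\dim\KK_{\omega,\lambda}\leq1$. So there
is a closed subspace $\HH_1\subset\HH$ of codimension at most one on which
$L_\omega(z)$, $z=\lambda+i\epsilon$, is bounded below uniformly for small
$\epsilon$. Choose a unit vector $\xi=\xi(z)\in\C^2$ such that
$$
w:=\gamma(H_\omega-z)^{-1}(\xi_1f_1+\xi_2f_2)\in\HH_1 .
$$
By \eqref{res}, $L_\omega(z)w$ is bounded, and so is $w$. Therefore
$|R(z)\xi|\leq C$, which gives $|\det R(z)|\leq C\|R(z)\|$.

Put $\sigma:=\sigma_{\omega,f_1}+\sigma_{\omega,f_2}$, and let $\varrho(\lambda)$ be
the density of the matrix spectral measure of $(f_1,f_2)$ with respect to $\sigma$.
By Poltoratski's theorem, for $\sigma_{\mathrm{sing}}$-almost every $\lambda$ one
has $|\operatorname{tr}R(z)|\to\infty$ and
$R(z)/\operatorname{tr}R(z)\to\varrho(\lambda)$. Hence $\det\varrho=0$ holds
$\sigma_{\mathrm{sing}}$-almost everywhere on $(0,\infty)$.

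In a direct integral representation of the singular part, the values of the
elements of $\mathscr D$ span almost every fibre, and we have shown that any two of
them are linearly dependent. So the fibres over $(0,\infty)$ have dimension at most
one. The kernel of $H_\omega$ consists of constants, and (c) follows.
\end{proof}

\section{Proof of Theorem \ref{baire}}

The idea is to show that an eigenvalue which survives all small perturbations in
$U$ obeys a resolvent estimate that leaves no room for other spectrum nearby.

Let $v$ run through a countable dense set of nonzero real functions in $L^2(M,g)$,
and $I$ through the compact intervals in $(0,\infty)$ with rational endpoints. Put
$$
\mathscr F=\mathscr F(v,I):=\big\{h\in\MM_U:\
\sigma_{h,v}(\{\lambda\})\geq\tfrac34b_h(v,v)\text{ for some }\lambda\in I\big\}.
$$
For $h\in\mathscr F$ the number $\lambda=\lambda(h)$ is unique. Every positive
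eigenvalue of every $H_h$ arises in this way for some $(v,I)$. Let $u_h$ be the
normalized projection of $v$ onto the eigenspace of $\lambda(h)$, and set
$$
\alpha(h):=b_h(u_h,v)/b_h(v,v)^{1/2}\in[\sqrt3/2,1].
$$
By the weak continuity of $\sigma_{h,v}$, the set $\mathscr F$ is closed,
$\lambda(h)$ is continuous and $\alpha$ is upper semicontinuous. All of this holds
even for uniform convergence of metrics.

If $h_n\to h$ uniformly in $\mathscr F$, then
\begin{equation}\label{osc}
\liminf_n\alpha(h_n)\geq\alpha(h)-\epsilon\quad\Longrightarrow\quad
\limsup_n\|u_{h_n}-u_h\|^2_{L^2(M,h)}\leq4\epsilon .
\end{equation}
Indeed, a weak limit $w$ of a subsequence of $(u_{h_n})$ lies in the eigenspace of
$\lambda(h)$. So along this subsequence $\alpha(h_n)\to\alpha(h)b_h(w,u_h)$, and
thus $b_h(w,u_h)\geq1-2\epsilon$.

\begin{Lemma}\label{persist}
Every nonempty open subset $\OO$ of $\MM_U$ with $\OO\subset\mathscr F$ contains a
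metric $h_0$ for which $\lambda(h_0)$ is a simple isolated eigenvalue.
\end{Lemma}

\begin{proof}
\emph{Step 1: choice of $h_0$.} Being semicontinuous on a Baire space, $\alpha$ has
a point of continuity $h_*\in\OO$. By \eqref{osc} and elliptic regularity,
$u_h\to u_{h_*}$ in $C^1_{\mathrm{loc}}$ as $h\to h_*$. By Lemma \ref{nondeg}(i), we
can choose balls $B'\Subset B\Subset U$, a tensor $k_0$ with compact support in $B'$
and $c>0$ such that
\begin{equation}\label{low}
|u_h|\geq c\ \text{ and }\ |du_h|\geq c\ \text{ on }\overline B,\qquad
Q^{k_0}_{h,\lambda(h)}(u_h,u_h)\geq c
\end{equation}
for all $h$ near $h_*$.

Choose $l\geq1$ and a small ball $\OO_1\subset\OO$ about $h_*$, with respect to the
norm $\|\cdot\|:=\|\cdot\|_{C^{l,1/2}}$, on which \eqref{low} holds. By the Schauder
estimates, $u_h$ is bounded in $C^{l+1,1/2}(\overline B)$ for $h\in\OO_1$. In Steps
1 and 2, the constants $c,C,C_1$ depend only on the choices made so far.

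Let $\epsilon>0$ be small in terms of these constants. Pick $h_0\in\OO_1$ with
$\alpha(h_0)$ sufficiently close to $\inf_{\OO_1}\alpha$. By \eqref{osc}, and the
Schauder estimates applied to $u_h-u_{h_0}$, there is a $\|\cdot\|$-ball
$\OO_2\subset\OO_1$ about $h_0$, of radius at most $\epsilon$, on which
\begin{equation}\label{close}
\|u_h-u_{h_0}\|_{L^2(M,g)}+\|u_h-u_{h_0}\|_{C^{l+1,1/2}(\overline B)}\leq\epsilon .
\end{equation}

\emph{Step 2: an a priori estimate.} For $w\in V$ put
$$
|w|_*:=\sup\Big|\int\big(dw(\Xi)+\xi w\big)\,d\mu_g\Big| .
$$
The supremum is over smooth real vector fields $\Xi$ and functions $\xi$ with
compact supports in $B$ and $\|(\Xi,\xi)\|\leq1$.

Let $h\in\OO_2$, and write $\lambda=\lambda(h)$, $u=u_h$, $Q^k=Q^k_{h,\lambda}$. By
\eqref{low}, the pointwise map in Lemma \ref{nondeg}(i) has a left inverse whose
coefficients are smooth and bounded in $C^{l,1/2}(\overline B)$. So each of the
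above integrals equals $Q^k(u,w)$ for some smooth $k$ with compact support in $B$
and $\|k\|\leq C$. Hence, with the supremum taken over such tensors,
\begin{equation}\label{onto}
|w|_*\leq C\sup_{\|k\|\leq1}|Q^k(u,w)| .
\end{equation}
If $h'=h+\kappa\in\OO_2$, where $\kappa$ has compact support in $B$, then Taylor's
formula and \eqref{close} give
\begin{equation}\label{taylor}
\big|(A_{h'}(\lambda)-A_h(\lambda))(u_{h'},w)-Q^\kappa(u,w)\big|
\leq C\epsilon\|\kappa\|\,|w|_* .
\end{equation}
For $w=u$, the first term on the left equals
$(\lambda(h')-\lambda)b_{h'}(u_{h'},u)$, so that
\begin{equation}\label{move}
(\lambda(h')-\lambda)\,b_{h'}(u_{h'},u)=Q^\kappa(u,u)+O(\epsilon\|\kappa\|),
\qquad\tfrac12\leq b_{h'}(u_{h'},u)\leq2 .
\end{equation}

Now let $h=h_t:=h_0+tk_0$ with $|t|\leq r$. Let $k$ have compact support in $B$ and
$\|k\|\leq r$, and consider $h'=h+k+sk_0$ with $|s|\leq C_1r$. We take $r>0$ so
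small that all these metrics lie in $\OO_2$. If $C_1$ is large and $\epsilon$ is
small, then by \eqref{low} and \eqref{move} the difference $\lambda(h')-\lambda$ has
opposite signs at $s=\pm C_1r$. So we can choose $s$ with $\lambda(h')=\lambda$.
For this choice $A_{h'}(\lambda)u_{h'}=0$, and therefore
$$
|(A_{h'}(\lambda)-A_h(\lambda))(u_{h'},w)|=|A_h(\lambda)(u_{h'},w)|
\leq C\|A_h(\lambda)w\|_{V'} .
$$
Assume that $Q^{k_0}(u,w)=0$. Then \eqref{taylor} yields
$$
|Q^k(u,w)|\leq C\|A_h(\lambda)w\|_{V'}+C\epsilon r|w|_* .
$$
Take the supremum over $k$ and use \eqref{onto}. For small $\epsilon$ the last term
is absorbed, and we obtain $r|w|_*\leq C\|A_h(\lambda)w\|_{V'}$.

The seminorm $|w|_*$ dominates a negative Sobolev norm of $w$ on compact subsets of
$B$. Interior elliptic regularity thus bounds
$\|w\|_{B'}:=\|w\|_{W^{1,2}(B')}$ by a multiple of $\|A_h(\lambda)w\|_{V'}$,
uniformly in $t$. Finally, the condition $Q^{k_0}(u,w)=0$ can always be achieved by
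subtracting a multiple of $u$ from $w$.

From now on we write $\lambda_t=\lambda(h_t)$ and $u_t=u_{h_t}$, and constants may
also depend on $h_0$ and $r$. We have proved that for $|t|\leq r$ and $w\in V$ there
is $\zeta\in\C$ with
\begin{equation}\label{apriori}
\|w-\zeta u_t\|_{B'}\leq C\|A_{h_t}(\lambda_t)w\|_{V'} .
\end{equation}
For $t=0$, this and unique continuation show that $\lambda_0$ is simple.\smallskip

\emph{Step 3: isolation.} Let $t\neq0$ be small and $w\in V$. Put
$$
\rho:=\|A_{h_0}(\lambda_t)w\|_{V'},\qquad
W:=A_{h_t}(\lambda_t)-A_{h_0}(\lambda_t).
$$
The form $W$ is an integral over $B'$ with coefficients of size $O(|t|)$. So
\eqref{apriori} gives
$$
\|w-\zeta u_t\|_{B'}\leq C(\rho+|t|\,\|w\|_{B'}).
$$
Moreover, $|W(u_t,w)|=|A_{h_0}(\lambda_t)(u_t,w)|\leq C\rho$, while
$|W(u_t,u_t)|\geq c|t|/2$ by \eqref{low}. Hence
$|\zeta|\leq C\rho/|t|+C\|w-\zeta u_t\|_{B'}$. Combining the two bounds, we get
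$\|w\|_{B'}\leq C\rho/|t|+C|t|\,\|w\|_{B'}$, and for small $t$ the last term is
absorbed.

By \eqref{move}, the continuous function $\lambda_t-\lambda_0$ has the sign of $t$
and is comparable to $t$. Thus there is a bounded punctured neighbourhood $S$ of
$\lambda_0$ such that
$$
\|w\|_{B'}\leq C|\lambda-\lambda_0|^{-1}\|A_{h_0}(\lambda)w\|_{V'}
\qquad\text{for all }\lambda\in S,\ w\in V .
$$
Applied to $w\in\Ran E_{h_0}([\lambda-s,\lambda+s])$, this gives
$\|1_{B'}E_{h_0}([\lambda-s,\lambda+s])\|\leq Cs/|\lambda-\lambda_0|$. So for
$f\in L^2(B')$ we have $\sigma_{h_0,f}([\lambda-s,\lambda+s])=O(s^2)$, locally
uniformly in $\lambda\in S$. Subdividing intervals, we get $\sigma_{h_0,f}(S)=0$.

Consequently every $w\in\Ran E_{h_0}(S)$ vanishes on $B'$. For such $w$, the
function $(\tau,x)\mapsto(\cosh(\tau\sqrt{H_{h_0}})w)(x)$ is harmonic on
$\R\times M$ and vanishes on $\R\times B'$. By unique continuation $w=0$. Hence
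$E_{h_0}(S)=0$, and $\lambda_0$ is isolated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{baire}]
Let $\mathscr G(v,I)$ be the set of interior points $h$ of $\mathscr F(v,I)$ for
which $\lambda(h)$ is simple and isolated. It is open, by the continuity of
$\lambda(h)$ and the perturbation theory of isolated eigenvalues \cite{Ka}. It is
dense in the interior of $\mathscr F(v,I)$ by Lemma \ref{persist}. So
$\mathscr F(v,I)\setminus\mathscr G(v,I)$ is closed and nowhere dense. Outside the
union of these countably many sets, all positive eigenvalues are simple and
isolated.
\end{proof}

\appendix
\section{Boundary values and unique continuation}\label{app}

We collect the classical theorems that were quoted by name.\smallskip

\emph{Birman-\`Entina} (\cite{BE}; see also \cite[Section 1]{Ya}). If $H$ is
self-adjoint and $G_1,G_2$ are Hilbert-Schmidt, then for almost every
$\lambda\in\R$ the operator $G_1(H-\lambda-i\epsilon)^{-1}G_2$ converges in
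Hilbert-Schmidt norm as $\epsilon\downarrow0$.\smallskip

\emph{Fatou, de la Vall\'ee Poussin, Poltoratski} (\cite{Po} for the last
assertion). Let $\sigma$ be a finite positive measure on $\R$, with Borel transform
$F_\sigma(z)=\int(x-z)^{-1}d\sigma(x)$, and let $\epsilon\downarrow0$. Then
$\operatorname{Im}F_\sigma(\lambda+i\epsilon)$ tends to $\pi\,d\sigma/d\lambda$ for
Lebesgue almost every $\lambda$, and to $\infty$ for
$\sigma_{\mathrm{sing}}$-almost every $\lambda$. If $\varrho\in L^1(\sigma)$, then
$F_{\varrho\sigma}(\lambda+i\epsilon)/F_\sigma(\lambda+i\epsilon)\to\varrho(\lambda)$
for $\sigma_{\mathrm{sing}}$-almost every $\lambda$.\smallskip

\emph{Aronszajn} \cite{Ar}. A solution of $(\Delta+\lambda)u=0$ on a connected
smooth Riemannian manifold which vanishes on a nonempty open set vanishes
identically.

\end{document}
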